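\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\N{\mathcal{N}}
\def\Sp{\mathcal{S}}
\def\Co{\mathcal{C}}
\def\Oo{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Maxwell equations with data on disjoint sets]{Generic uniqueness for Maxwell equations with data on arbitrary disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse problem for the time-harmonic Maxwell equations at one frequency, with inputs and measurements on two arbitrary open subsets of the boundary of an arbitrary smooth domain in $\R^3$. The sets may be small and far apart. We prove that these data determine a generic smooth lossless medium among all smooth media that agree with it near one point of the measurement set, and that genericity cannot be dropped. The inputs need not be known: a generic medium is determined by the collection of fields seen in any small ball. The same results hold for the Schr\"odinger equation.
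\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of an isotropic electromagnetic medium from measurements at a single frequency, when the sources and the receivers occupy unrelated parts of the boundary. No geometric condition is imposed on the two parts or on the domain.

Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary and outer normal $\nu$. A \emph{medium} is a pair $m=(\eps,\mu)$ of complex functions with positive real parts. For a fixed $\omega>0$, the field $u=(E,H)$ satisfies
\begin{equation}\label{maxwell}
\curl E=i\omega\mu H,\qquad \curl H=-i\omega\eps E .
\end{equation}
If $\omega$ is not a resonant frequency, a solution is determined by the trace $\nu\times E$. For open sets $\Gamma_1,\Gamma_2\subset\partial\Omega$ one then has the partial admittance map
\[
\Lambda^{\Gamma_1,\Gamma_2}:\ \nu\times E\mapsto \nu\times H|_{\Gamma_2},\qquad \supp(\nu\times E)\subset\Gamma_1 .
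\]
We ask whether this map determines $m$.

For $\Gamma_1=\Gamma_2=\partial\Omega$ it does \cite{OPS,OS,KSaU}. Chung, Ola, Salo and Tzou \cite{COST} proved uniqueness when $\Gamma_1=\partial\Omega$ and $\Gamma_2$ is a neighbourhood of a front face, following the scalar results of \cite{BU,KSU}. The case $\Gamma_1=\Gamma_2$ was treated in \cite{COS} when the rest of the boundary is flat or spherical, and in \cite{BMR} when the medium is known near the whole boundary. For the smooth Calder\'on problem, uniqueness with $\Gamma_1=\Gamma_2$ arbitrary is the subject of the recent preprint \cite{OA}.

In all these results the two sets overlap. The problem with disjoint sets, posed in \cite{KS} and \cite{DKN2}, is much less understood. There is uniqueness in the plane for alternating arcs \cite{IUY}, and there are counterexamples on cylinders \cite{DKN1,DKN2}. The problem is delicate even when all frequencies are available \cite{LO,Y}. We show that in three dimensions the failure of uniqueness is exceptional, whatever the sets are.

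Let $\mathcal M$ be the space of pairs of positive functions in $C^\infty(\overline\Omega)$, with the $C^\infty$ topology. It is a Baire space.

\begin{thm}\label{main1}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal M$ with the following property. Let $m_1\in\mathcal G$, let $m_2$ be any medium in $C^\infty(\overline\Omega)$, and suppose that $\omega$ is resonant for neither. Let $\Gamma_1,\Gamma_2$ be any nonempty open subsets of $\partial\Omega$. If
\[
\Lambda_1^{\Gamma_1,\Gamma_2}=\Lambda_2^{\Gamma_1,\Gamma_2},
\]
and $m_1=m_2$ in a neighbourhood in $\overline\Omega$ of some point of $\Gamma_2$, then $m_1\equiv m_2$ in $\Omega$.
\end{thm}

This is a consequence of a result in which the inputs are not recorded and no part of the medium is assumed known. For a nonempty open set $\Gamma\subset\partial\Omega$, let $\Sp_j(\Gamma)$ be the space of $L^2$ solutions of \eqref{maxwell} for the medium $m_j$ with $\supp(\nu\times E)\subset\overline\Gamma$.

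\begin{thm}\label{main2}
Let $m_1\in\mathcal G$, let $m_2$ be any medium in $C^\infty(\overline\Omega)$, and suppose that $\omega$ is resonant for neither. If
\[
\{u|_V\,;\,u\in\Sp_1(\Gamma)\}=\{u|_V\,;\,u\in\Sp_2(\Gamma)\}
\]
for some nonempty open sets $V\subset\Omega$ and $\Gamma\subset\partial\Omega$, then $m_1\equiv m_2$ in $\Omega$.
\end{thm}

Only the first medium has to be generic. Some such restriction is necessary.

\begin{prop}\label{example}
Let $\Omega$ be the unit ball, and let $\overline\Gamma_1\subset\{x_3>0\}$ and $\overline\Gamma_2\subset\{x_3<0\}$. There are distinct $m_1,m_2\in\mathcal M$, equal near $\overline\Gamma_1\cup\overline\Gamma_2$, such that $\Lambda_1^{\Gamma_1,\Gamma_2}=\Lambda_2^{\Gamma_1,\Gamma_2}$ at every nonresonant frequency.
\end{prop}

The method also applies to the scalar problems.

\begin{thm}\label{main3}
Theorems \ref{main1} and \ref{main2} hold for $-\Delta+q$ and its Dirichlet-to-Neumann map, with $q_1$ in a dense $G_\delta$ subset of $C^\infty(\overline\Omega;\R)$ and $q_2\in C^\infty(\overline\Omega;\C)$, provided that $0$ is a Dirichlet eigenvalue for neither. Theorem \ref{main1} also holds for $\dv(\gamma\nabla\,\cdot\,)$, with $\gamma_1$ generic and $\gamma_2$ arbitrary among smooth positive conductivities.
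\end{thm}

We do not know whether the agreement near a point of $\Gamma_2$ can be omitted in Theorem \ref{main1}. Our proof also uses that $m_1$ is real.

The usual argument needs many solutions with controlled growth that vanish off $\Gamma_1$ or $\Gamma_2$, and these are not available for general sets. We look instead at the edge of the region where two media with the same data agree. Across this edge, solutions for either medium continue as solutions for the other. We call such a configuration a wall. At small scales the continuation behaves like a Gelfand--Levitan transformation: its value at $x$ depends only on the solution near the segment from $x$ to its mirror image. It follows that a wall reflects a holomorphic family of complex geometrical optics (CGO) solutions into another family of the same kind.

The main new point is that no such family can pass through a small non-analytic scatterer unless it is exponentially small. If one scatterer is placed in front of a wall in an analytic medium, the wall therefore cannot reflect, and Gaussian beams show that there is no wall. The second medium may depend on the scatterer in an uncontrolled way. This is harmless, because in front of the wall the reflected wave solves the equations for the first medium. Baire's theorem completes the proof.

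Several ingredients come from earlier work. Kernels that solve different equations in their two variables, used at a point where a ball touches the unknown region, are central to \cite{OA}; we use none of the results of that paper. Lemma \ref{continuation} is a form of quantitative Runge approximation \cite{RS}. Destroying solutions of an overdetermined system by small non-analytic perturbations is an idea from CR geometry \cite{N,JT}. Exponentially accurate solutions for analytic coefficients were applied to linearized partial data problems in \cite{SjU}. The Dirac reduction and the last step of the recovery follow \cite{OS,KSaU,COST}, and Proposition \ref{example} adapts the one-dimensional mechanism of \cite{DKN2}.

\section{Reduction to a local problem}

Replacing $m$ by $\omega m$, we take $\omega=1$. Put
\[
Lu=(\curl H+i\eps E,\ \curl E-i\mu H).
\]
For the bilinear $L^2$ pairing on a smooth domain $U$ we have
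\begin{equation}\label{green}
\langle Lu,u'\rangle-\langle u,Lu'\rangle=\int_{\partial U}\nu\cdot(E\times H'-E'\times H)\,dS .
\end{equation}
In the absence of resonance, $L$ with the condition $\nu\times E=0$ has a bounded symmetric inverse $G$ on $L^2(U)$. A subscript $j$ refers to the medium $m_j$, and $\N_j(U)$ is the space of $L^2$ solutions of $L_ju=0$ in $U$. We write $B_r=B(0,r)$, and $\|\cdot\|_U$ is the $L^2(U)$ norm.

For a $C^3$ medium, solutions satisfy a system $\Delta u=A_1\nabla u+A_0u$ with bounded coefficients. They are $C^1$, and they obey interior estimates and unique continuation. We recall H\"ormander's estimate \cite[Section 8.3]{H1}. Suppose that on a compact set $\nabla\varphi\neq0$ and
\begin{equation}\label{hormander}
\varphi''(\nabla\varphi,\nabla\varphi)+\varphi''(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .
\end{equation}
Then for $u$ supported in this set and $\tau$ large,
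\begin{equation}\label{carleman}
\tau^{3/2}\|e^{\tau\varphi}u\|+\tau^{1/2}\|e^{\tau\varphi}\nabla u\|\le C\|e^{\tau\varphi}\Delta u\| .
\end{equation}
The weights $|x-a|^{\pm t}$ satisfy \eqref{hormander} for every $t>0$. Taking $t$ small gives the following inequalities for solutions, where $r_1<r_2<r_3$ and $A(r,r')=\{r<|x-a|<r'\}$:
\begin{align}
\|u\|_{B(a,r_2)}&\le C\|u\|_{B(a,r_1)}^{\gamma}\|u\|_{B(a,r_3)}^{1-\gamma},&&0<\gamma<\frac{\log(r_3/r_2)}{\log(r_3/r_1)},\label{balls}\\
\|u\|_{A(r_2,r_3)}&\le C\|u\|_{A(r_3,2r_3)}^{\gamma}\|u\|_{A(r_1,2r_3)}^{1-\gamma},&&0<\gamma<\frac{\log(r_2/r_1)}{\log(r_3/r_1)}.\label{shells}
\end{align}
The constants are locally uniform in the centre and the radii.

\begin{lemma}\label{continuation}
Let $X$ be a Hilbert space, let $T:X\to\N_2(B(a,r_3))$ be bounded, and put $Au=Tu|_{B(a,r_1)}$. Suppose that $v\in L^2(B(a,r_1))$ satisfies
\[
|\langle F,v\rangle|\le\|A^tF\|^\gamma\|F\|^{1-\gamma},\qquad F\in L^2(B(a,r_1)),
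\]
where $\log(r_2/r_1)/\log(r_3/r_1)<\gamma<1$. Then $v$ extends to an element of $\N_2(B(a,r_2))$, with norm bounded independently of $v$.
\end{lemma}

\begin{proof}
For $0<t\le1$ we have $|\langle F,v\rangle|\le t^{\gamma-1}\|A^tF\|+t^\gamma\|F\|$. By the Hahn--Banach theorem there is $u_t\in X$ with $\|u_t\|\le t^{\gamma-1}$ and $\|Au_t-v\|\le t^\gamma$. We may use \eqref{balls} with an exponent $\gamma'>1-\gamma$, and obtain
\[
\|T(u_{t/2}-u_t)\|_{B(a,r_2)}\le Ct^{\gamma+\gamma'-1}.
\]
Hence $Tu_{2^{-k}}$ converges in $B(a,r_2)$ to the required extension.
\end{proof}

\begin{defn}\label{wall}
Let $R$ be large and $N\ge1$. A pair $(m_1,m_2)$ of $C^3$ media in $\overline B_R$ is an \emph{$(R,N)$-wall} if the following hold.
\begin{enumerate}
\item[(i)] $|m_j|+|\nabla\log m_j|\le R^{-2}$ for $j=1,2$.
\item[(ii)] $m_1=m_2$ for $x_3<0$, and $|m_1-m_2|\ge1/N$ somewhere in $\overline B_{1/R}$.
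\item[(iii)] Let $|a|\le R/4$, $a_3\le-1/R$ and $1/R\le r\le R/2$. For $j=1,2$, every $v\in\N_j(B(a,r+1/R))$ agrees near $a$ with some $v'\in\N_{3-j}(B(a,r))$, and $\|v'\|\le N\|v\|$.
\end{enumerate}
\end{defn}

We call $v'$ the \emph{continuation} of $v$. It is unique, and it equals $v$ for $x_3<0$. A medium satisfying (i) is not resonant in $B_R$, since the Friedrichs inequality gives $\|u\|\le CR^{-1}\|u\|$ for any solution with $\nu\times E=0$.

If $S$ is an orientation preserving similarity of $\R^3$ with scale factor $\ell$, it pulls back solutions for $m$ to solutions for $m^S=\ell\,m\circ S$.

\begin{prop}\label{reduction}
Let $m_1\not\equiv m_2$ be smooth nonresonant media such that $\Sp_1(\Gamma)$ and $\Sp_2(\Gamma)$ have the same restrictions to $V$. For each large $R$ there is a nonempty open set of similarities $S$ such that $S(\overline B_R)\subset\Omega$ and $(m_1^S,m_2^S)$ is an $(R,N)$-wall for some $N$.
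\end{prop}

\begin{proof}
Neither $E$ nor $H$ vanishes on an open set for a nonzero solution, so $m_1=m_2$ in $V$. Let $U$ be a component of the interior of $\{m_1=m_2\}$ that meets $V$. By unique continuation and the closed graph theorem, there is an isomorphism $T:\Sp_1(\Gamma)\to\Sp_2(\Gamma)$ with $Tu=u$ in $U$. As $U\ne\Omega$, there is a ball $K=B(a_0,r_0)\subset U$ with $B(a_0,10r_0)\subset\Omega$ whose boundary contains a point $p\in\partial U$. Then $p\in\supp(m_1-m_2)$.

We first localize $T$. Let $v\in\N_1(B(a_0,3r_0))$, $F\in L^2(K)$ and $w=G_1F$. If $\chi\in C_c^\infty(B(a_0,3r_0))$ equals $1$ in $B(a_0,2r_0)$, then
\begin{equation}\label{dual}
|\langle F,v\rangle|=|\langle w,L_1(\chi v)\rangle|\le C\|v\|\,\|w\|_{\supp\nabla\chi}.
\end{equation}
Let $A:\Sp_1(\Gamma)\to L^2(K)$ be the restriction. By \eqref{green}, $\|A^tF\|$ controls a negative Sobolev norm of the tangential magnetic trace of $w$ on compact parts of $\Gamma$. The tangential electric trace vanishes, and every $C^k$ norm of $w$ near $\Gamma$ is $O(\|F\|)$. By interpolation and the equations, $w$ and $\nabla w$ are $O(\|A^tF\|^{1/2}\|F\|^{1/2})$ on an open part of $\Gamma$. The Cauchy problem is H\"older stable on compact subsets of the connected set $\Omega\setminus\overline K$; see \cite{LR}, whose Carleman argument applies to our system. Thus for some $\gamma>0$,
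\[
|\langle F,v\rangle|\le C\|v\|\,\|A^tF\|^\gamma\|F\|^{1-\gamma}.
\]
By Lemma \ref{continuation} there are $\rho>0$ and a bounded map
\[
T_0:\N_1(B(a_0,3r_0))\to\N_2(B(a_0,r_0+\rho)),\qquad T_0v=v\text{ in }K .
\]

We now repeat the argument with $X=\N_1(B(a_0,3r_0))$ and $T_0$. Let $B(a,d)\subset K$, let $d<r<r'<r''<\min(\rho,r_0)$, and take $v\in\N_1(B(a,r''))$, $F\in L^2(B(a,d))$ and $w=G_1F$. Let $A:X\to L^2(B(a,d))$ be the restriction. If $J$ vanishes in $B(a_0,3r_0)$, then $G_1J$ restricts to an element of $X$ and $\langle w,J\rangle=\langle F,G_1J\rangle$. Therefore $\|w\|_{A(4r_0,8r_0)}\le C\|A^tF\|$. Using \eqref{dual} with $\nabla\chi$ supported in $A(r',r'')$, and then \eqref{shells}, we get the hypothesis of Lemma \ref{continuation}, up to a factor $C\|v\|$, for every $\gamma<\log(r'/d)/\log(4r_0/d)$. Hence $v|_{B(a,d)}$ extends boundedly to $\N_2(B(a,r))$ provided that
\begin{equation}\label{logs}
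\frac{\log(r'/d)}{\log(r/d)}>\frac{\log(4r_0/d)}{\log(\rho/d)} .
\end{equation}
Take $d=\ell/2R$, $\ell/R\le r\le\ell R/2$, $r'=r+d$ and $r''=r+2d$. The left side of \eqref{logs} is at least $1+c_R$ with $c_R>0$, and the right side tends to $1$ as $\ell\to0$. The same holds with the media interchanged.

Let $n$ be the outer normal of $K$ at $p$. Choose $S$ with a small scale factor $\ell$, taking the direction $e_3$ to $n$ and the origin to $p-\ell n/2R$. Then $S(\overline B_R\cap\{x_3\le0\})\subset K$ and $p\in S(B_{1/R})$. These conditions are open in $S$. Together with the above they give (i)--(iii).
\end{proof}

Write $x^*=(x_1,x_2,-x_3)$, also for complex vectors. Let $I(x)$ be the segment $[x^*,x]$ if $x_3\ge0$, and $I(x)=\{x\}$ if $x_3<0$. From now on $G_j$ is the inverse of $L_j$ in $B_R$. By interior estimates its kernel $G_j(x,y)$ is continuous for $x\ne y$.

\begin{lemma}\label{kernels}
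For each $\delta>0$ there is $R(\delta)$ such that every wall with $R\ge R(\delta)$ has bounded continuous kernels $K_1,K_2$ on the set
\[
\{(x,y)\in B_{1000}\times B_{1000}\,;\ \operatorname{dist}(y,I(x))>\delta\}
\]
with the following properties. The function $K_j(\,\cdot\,,y)$ agrees with every continuation of $G_j(\,\cdot\,,y)$. Its columns solve $L_{3-j}u=0$ in $x$, its rows solve $L_ju=0$ in $y$, and $K_j=G_j$ for $x_3<0$.
\end{lemma}

\begin{proof}
If $|y-a|\le|x-a|$ for all $a$ with $a_3<0$, then $y_1=x_1$, $y_2=x_2$, $y_3\le x_3$ and $|y_3|\le|x_3|$. This means that $y\in I(x)$. By compactness, finitely many such $a$ suffice to make $|y-a|-|x-a|$ uniformly positive on the set in question. For large $R$ we may then define $K_j(x,y)$ by continuing $G_j(\,\cdot\,,y)$ to a ball $B(a,r)$ that contains $x$.

If two balls with centres in $\{x_3<0\}$ meet, their intersection is convex and meets $\{x_3<0\}$. By unique continuation, the definition is independent of the ball. The remaining assertions hold because continuation is a bounded linear map.
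\end{proof}

\section{CGO solutions and their reflections}

We use the quaternionic form \cite{Kr} of the Dirac reduction. Identify $\C\oplus\C^3$ with the complex quaternions, and let
\[
D(\phi,e)=(-\dv e,\nabla\phi+\curl e),\qquad M_A(\phi,e)=(-A\cdot e,\ \phi A+e\times A).
\]
The symbol of $D$ is a left multiplication, $D^2=-\Delta$, and $M_A$ is right multiplication by $A$. On pairs of quaternions put
\[
W=\begin{pmatrix}M_A&-i\kappa\\ i\kappa&M_B\end{pmatrix},\qquad A=\nabla\log\sqrt\eps,\quad B=\nabla\log\sqrt\mu,\quad\kappa=\sqrt\eps\sqrt\mu .
\]
Since $W$ commutes with left multiplications,
\[
(D+W)(D-W)=-\Delta+Q,\qquad Q=-[D,W]-W^2,
\]
where $Q$ is a matrix function. The same is true with $W^t$ in place of $W$. For $z_0=((1,0),(0,0))$ one finds
\begin{equation}\label{q}
Qz_0=((q,0),\bullet),\qquad q=\frac{\Delta\sqrt\eps}{\sqrt\eps}-\eps\mu ,
\end{equation}
where the second quaternion will not be needed. If $Y=((\phi,\sqrt\eps E),(\psi,\sqrt\mu H))$, the equation $(D+W)Y=0$ reads
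\begin{equation}\label{dirac}
\begin{aligned}
\dv(\eps E)&=-i\eps\sqrt\mu\,\psi,&\quad \eps^{-1}\nabla(\sqrt\eps\phi)+\curl E&=i\mu H,\\
\dv(\mu H)&=i\mu\sqrt\eps\,\phi,&\quad \mu^{-1}\nabla(\sqrt\mu\psi)+\curl H&=-i\eps E .
\end{aligned}
\end{equation}
Taking divergences shows that $\phi$ and $\psi$ solve homogeneous scalar elliptic equations. The case $\phi=\psi=0$ is the Maxwell system, and we then write $Y=Y[u]$.

Throughout this section $m_0=(\eps_0,\mu_0)$ is a \emph{reference medium}: $\log\eps_0$ and $\log\mu_0$ are real polynomials, and Definition \ref{wall}(i) holds. The sign $\lesssim$ hides factors that may depend on the media and on $\delta,R,N$, but not on the complex frequency. \emph{The letters $C$ and $c$ denote positive constants that are independent of all of these.}

\subsection{Construction of the incident waves}

The following lemma is proved in the appendix.

\begin{lemma}\label{cauchy}
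Let $Q$ be an entire matrix function, and write $x=(t,y)\in\R\times\R^2$. Let $\xi\in\C^2$, $\sigma^2=-\xi\cdot\xi$ and $\re\sigma\ge0$. Let $f_0,f_1$ lie in a locally bounded family of entire functions of $y$. The problem
\[
(-\Delta+Q)Z=0,\qquad Z|_{t=0}=e^{\xi\cdot y}f_0,\quad\partial_tZ|_{t=0}=e^{\xi\cdot y}f_1
\]
has a solution in $\R^3$ that depends holomorphically on $(\xi,f_0,f_1)$. For every $\delta>0$, on compact sets,
\[
|Z|\lesssim\exp(\re\xi\cdot y+|t|\re\sigma+\delta|\xi|).
\]
If instead $f_0=z_0$, the functions $f_1-\sigma z_0$ lie in a locally bounded family, and $|\sigma|\ge c|\xi|$, then $Z=e^{\sigma t+\xi\cdot y}(z_0+O(1/|\sigma|))$ on compact subsets of $\{t\ge0\}$.
\end{lemma}

This solves the Cauchy problem for $L_0$. Prescribe the tangential parts of $E$ and $H$ on a plane. The normal components of \eqref{maxwell} then determine their normal parts, and hence $Y[u]$ on the plane. Choose $Z$ freely on the plane, and choose its normal derivative so that $(D-W_0)Z=Y[u]$ there. Then $(D-W_0)Z$ solves \eqref{dirac}, and $\phi,\psi$ vanish because their Cauchy data do. Thus $(D-W_0)Z=Y[u]$ with $L_0u=0$. By interior estimates on balls of radius $1/(1+|\xi|)$, each derivative costs a factor $1+|\xi|$.

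Every complex null vector has the form
\[
\zeta(s)=(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2),\qquad s\in\C^2 .
\]
Writing $\zeta=\lambda\zeta(1,\theta)$, we define the connected open cones
\begin{gather*}
\Co=\{|\theta|<1/4,\ |\arg\lambda|<\pi/3\},\qquad \Co_0=\{|\theta|<1/8,\ |\arg\lambda|<\pi/6\},\\
\Co_-=\{\zeta\in\Co\,;\,\re\zeta_3<-|\zeta|/100\}.
\end{gather*}
For $\zeta\in\Co$, prescribe on the plane $x_1=-5$
\[
(E_2,E_3)=(\partial_2,\partial_3)(\eps_0^{-1/2}e^{\zeta\cdot x}),\quad (H_2,H_3)=\Big(0,-i\eps_0^{1/2}\frac{\zeta_1}{\zeta_2}e^{\zeta\cdot x}\Big),\quad Z=e^{\zeta\cdot x}z_0 .
\]
There $Y[u]=D(e^{\zeta\cdot x}z_0)+O(1)e^{\zeta\cdot x}$, so the last part of Lemma \ref{cauchy} applies with $\sigma=\zeta_1$. We obtain solutions $v_\zeta$ of $L_0v=0$, holomorphic in $\zeta$, such that on compact subsets of $\{x_1>-5\}$
\begin{equation}\label{incident}
\begin{gathered}
Y[v_\zeta]=(D-W_0)Z_\zeta,\qquad Z_\zeta=e^{\zeta\cdot x}(z_0+O(1/|\zeta|)),\\
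|v_\zeta|\lesssim(1+|\zeta|)e^{\re\zeta\cdot x}.
\end{gathered}
\end{equation}
The main result of this section says that, once a scatterer is present, the continuation of $v_\zeta$ has almost the same growth as $v_\zeta$.

\begin{thm}\label{cgo}
There are $r_0>0$ and a nonnegative $h\in C_c^\infty(\{1/2<|x|<2,\ x_3<0\})$ with the following property. Let $\delta$ be sufficiently small, let $R\ge R(\delta)$, and let $m_0$ be a reference medium. Put $m_1=(\eps_0+sh,\mu_0)$, where $s>0$ is small depending only on $m_0$ and $R$. If $(m_1,m_2)$ is an $(R,N)$-wall, then the continuation $v_\zeta'$ of $v_\zeta|_{B_{1/2}}$ satisfies
\[
|v_\zeta'(x)|\lesssim e^{\re\zeta\cdot x+C\delta|\zeta|},\qquad|x|\le r_0,\quad\zeta\in\Co_0 .
\]
\end{thm}

We now fix the position of the scatterer. Choose orthonormal $\alpha,\beta\in\R^3$ with $(\alpha+i\beta)^*\in\Co_-$, so that $\alpha_3>0$. Let $\Oo$ be a relatively compact neighbourhood of $\alpha+i\beta$ in $\{\z^*\,;\,\z\in\Co_-\}\def\z{\zeta}$, and put $x_0=-\alpha$ and $\rho=\alpha_3/3$. The function $h$ will be positive exactly in $B(x_0,\eta)$, where $\eta\ll\rho$.

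\subsection{The reflected wave}

\begin{lemma}\label{reflected}
In the setting of Theorem \ref{cgo},
\begin{equation}\label{string}
|v_\zeta'(x)|\lesssim e^{C\delta|\zeta|}\max_{y\in I(x)}e^{\re\zeta\cdot y},\qquad x\in B_{1/4},\quad\zeta\in\Co .
\end{equation}
For $\zeta\in\Co_-$ there is a solution $w_\zeta$ of $L_2w=0$ in $U=(B_2\cap\{x_3<0\})\cup B_{1/4}$, holomorphic in $\zeta$, such that
\begin{align}
|w_\zeta|&\lesssim e^{\re\zeta^*\cdot x+C\delta|\zeta|}&&\text{in }U,\label{wbound}\\
|v_\zeta'+w_\zeta|&\lesssim e^{\re\zeta\cdot x+C\delta|\zeta|}&&\text{in }B_{1/4}.\label{tbound}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_{1/2})$ equal $1$ in $B_{1/3}$. Since $\chi v_\zeta=G_1L_1(\chi v_\zeta)$,
\[
v_\zeta'(x)=\int K_1(x,y)L_1(\chi v_\zeta)(y)\,dy,\qquad x\in B_{1/4}.
\]
The rows of $K_1$ are solutions, so we may replace $\chi$ by a cutoff to a $4\delta$-neighbourhood of $I(x)$. This gives \eqref{string}.

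Next we use the kernel of the opposite continuation. For $x\in B_2$, the function $y\mapsto K_2(y,x)$ is defined outside the $2\delta$-neighbourhood of
\[
P(x)=\{x\}\cup\{(x_1,x_2,t)\,;\,t\ge|x_3|\}.
\]
For a source $J$ supported in $B_{1000}$ outside that neighbourhood, put
\[
\mathcal UJ(x)=\int K_2(y,x)^tJ(y)\,dy .
\]
This solves $L_2u=0$ in $x$. It equals $G_2J$ if $J$ is supported in $\{y_3<0\}$, and we use this to extend $\mathcal U$ to all smooth sources supported in that half space.

Let now $\chi=1$ where $|(y_1,y_2)|\le3$ and $y_3\ge-3$, and let $\chi=0$ where $|(y_1,y_2)|\ge4$ or $y_3\le-4$. Let $\vartheta(y_3)$ equal $1$ for $y_3\le700$ and $0$ for $y_3\ge701$. In $B_2$ define
\[
\tilde v_\zeta=\mathcal U\big(\vartheta L_1(\chi v_\zeta)\big).
\]
Then $L_2\tilde v_\zeta=L_1v_\zeta$ in $B_2$, and the right side is supported in $\supp h$. Hence
\[
w_\zeta=\tilde v_\zeta-v_\zeta\ \text{ in }B_2\cap\{x_3<0\},\qquad w_\zeta=\tilde v_\zeta-v_\zeta'\ \text{ in }B_{1/4}
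\]
defines a solution of $L_2w=0$ in $U$, holomorphic in $\zeta$.

To estimate $\tilde v_\zeta(x)$, let $\chi_x$ equal $1$ within distance $3\delta$ of $P(x)$ and vanish beyond distance $4\delta$. Then
\[
\vartheta L_1(\chi v_\zeta)=\vartheta L_1(\chi_xv_\zeta)+L_1\big(\vartheta(\chi-\chi_x)v_\zeta\big)-[L_1,\vartheta](\chi-\chi_x)v_\zeta .
\]
The second term contributes nothing, since the columns of $K_2(\,\cdot\,,x)$ solve $L_1u=0$. For $\zeta\in\Co_-$, the third term is $O(e^{-2|\zeta|})$ by \eqref{incident}.

If $x_3\ge-10\delta$, the first term contributes $O(e^{\re\zeta\cdot x+C\delta|\zeta|})$, because $\re\zeta_3<0$. If $x_3<-10\delta$, then $\chi_x$ splits into two pieces. The piece $\chi'$ around $x$ contributes $G_2L_2(\chi'v_\zeta)(x)=v_\zeta(x)$. The piece around the half line from $x^*$ contributes $O(e^{\re\zeta\cdot x^*+C\delta|\zeta|})$. These bounds and \eqref{string} give \eqref{wbound} and \eqref{tbound}.
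\end{proof}

\subsection{The effect of the scatterer}

The next lemma does not involve $m_2$.

\begin{lemma}\label{scatterer}
There are $\eta,c>0$ and a neighbourhood $\Oo'\subset\Oo$ of $\alpha+i\beta$ such that the following holds for every reference medium and all small $s>0$. Let $\tau\ge1$, and let $w(x,\zeta)$ be holomorphic in $\zeta\in\tau\Oo$ and satisfy
\[
L_1w=0,\qquad|w|\le e^{\re\zeta\cdot(x-x_0)+\eta\tau}\qquad\text{in }B(x_0,2\rho).
\]
Then $|w(x,\zeta)|\lesssim e^{-c\tau}$ for $|x-x_0|\le\eta/2$ and $\zeta\in\tau\Oo'$.
\end{lemma}

\begin{proof}
In this proof we translate $x_0$ to the origin, and the constants $C,c_j$ are independent of $\eta$. Write $w=(E,H)$. For a solution $u$ of $L_0u=0$ with electric field $E_u$, put
\[
\mathcal A(u)=\langle w,L_1u\rangle_{B_\rho}=is\int hE\cdot E_u\,dx .
\]
Let $n=\alpha\times\beta$. For $\xi$ in the complexification of $n^\perp$, let $u_\xi$ be the solution of $L_0u=0$ whose tangential Cauchy data on $n^\perp$ are $e^{\xi\cdot x}$ times a fixed vector in $\C^4$. Put $\mathcal A(\zeta,\xi)=\mathcal A(u_\xi)$. Since $h$ is supported in $\overline B_\eta$, Lemma \ref{cauchy} gives
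\begin{equation}\label{smalltype}
|\mathcal A(\zeta,\xi)|\lesssim e^{C\eta(\tau+|\xi|)} .
\end{equation}

\emph{Step 1. We show that $\mathcal A(\zeta,\xi)$ is exponentially small.} Let $\zeta'=\xi+\sigma n$ be a null vector near $\tau(-\alpha+in)$, and put $k=\zeta+\zeta'$. The vectors $\alpha+i\beta$, $-\alpha+in$ and $n$ are linearly independent. Hence $(k,\sigma)\in\C^4$ are holomorphic coordinates for the pairs $(\zeta,\zeta')$ in a ball of radius $c_1\tau$ centred at $\tau(i\beta+in,i)$. By \eqref{green} and Lemma \ref{cauchy},
\begin{equation}\label{sphere}
\mathcal A=\int_{|x|=\rho}e^{k\cdot x}f(x,k,\sigma)\,dS,\qquad|f|\lesssim e^{C|\re\sigma|+C\eta\tau},
\end{equation}
with $f$ holomorphic in $(k,\sigma)$.

Let $X=\rho^{-2}\sum_j\partial_{k_j}^2$. For a positive integer $M$,
\[
\mathcal A=\sum_{l=0}^{2M}\binom{2M}{l}X^l(1-X)^{2M-l}\mathcal A .
\]
A term with $l\ge M$ contains only derivatives of $\mathcal A$ of orders between $M$ and $4M$, and for these we use \eqref{smalltype}. For $l<M$ we use \eqref{sphere} and the identity
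\[
(1-X)(e^{k\cdot x}f)=-\rho^{-2}e^{k\cdot x}\Big(2x\cdot\nabla_k+\sum_j\partial_{k_j}^2\Big)f,\qquad|x|=\rho .
\]
It shows that such a term contains only derivatives of $f$ of orders between $M$ and $4M$.

The absolute values of all the coefficients sum to at most $C^M$. By the Cauchy estimates, each derivative gains a factor $CM/\tau$ on the ball of radius $c_1\tau/2$. Taking $M$ to be the integer part of a small multiple of $\tau$, we get
\[
|\mathcal A|\lesssim\exp\big(-c_2\tau+C(|\re k|+|\re\sigma|+\eta\tau)\big).
\]
The centre of the ball is purely imaginary. So $|\mathcal A|\lesssim e^{(-c_2/2+C\eta)\tau}$ for $\zeta\in\tau\Oo'$ and $|\xi+\tau\alpha|\le c_3\tau$, with suitable $\Oo'$ and $c_3$. Since $\mathcal A$ is entire in $\xi$, the three circles theorem and \eqref{smalltype} give
\begin{equation}\label{smallA}
|\mathcal A(\zeta,\xi)|\lesssim e^{(-c_4+C\eta)\tau},\qquad\zeta\in\tau\Oo',\quad|\xi|\le\tau .
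\end{equation}

\emph{Step 2. We pass to general test solutions.} Let $\eta\ll r<\rho/2$, and let $u$ solve $L_0u=0$ with $\|u\|_{B_{2r}}\le1$. The system for $u$ has principal part $\Delta$ and entire coefficients. For $0<t\le1/4$, the boundary of
\[
\{x\in\C^3\,;\,|\operatorname{Im}x|<t(r^2-|\re x|^2)/r\}
\]
is noncharacteristic at its nonreal points. By Zerner's theorem \cite[Theorem 9.4.7]{H2}, whose proof applies to such systems, $u$ extends holomorphically to all these domains.

The tangential Cauchy data of $u$ on $n^\perp$ therefore have Taylor coefficients $O((10/r)^{|l|})$, $l\in\mathbb N^2$. The solutions with monomial data are $u_l=\partial_\xi^lu_\xi|_{\xi=0}$. The Cauchy estimates in $\xi$, together with Lemma \ref{cauchy} and \eqref{smallA}, give
\[
\sup_{B_\eta}|u_l|\lesssim(C\eta)^{|l|},\qquad|\mathcal A(u_l)|\lesssim(2|l|/\tau)^{|l|}e^{(-c_4+C\eta)\tau}.
\]
In particular the expansion of $u$ in the $u_l$ converges in $B_\eta$. Using the second bound for $|l|\le r\tau/40$ and the first for larger $|l|$, we obtain
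\begin{equation}\label{allu}
|\mathcal A(u)|\lesssim e^{C\eta\tau}\big(e^{-c_4\tau}+(C\eta/r)^{r\tau/40}\big)\|u\|_{B_{2r}} .
\end{equation}

\emph{Step 3. We use the sign of $h$.} The field $(E_0,H_0)=w+G_0(ishE,0)$ solves $L_0u=0$ in $B_{2r}$, with norm $O(e^{Cr\tau})$. Since $m_0$ is real, $u=(\overline E_0,-\overline H_0)$ is also a solution. If $s\|G_0\|\sup h\le1/2$, then
\[
|\mathcal A(u)|\ge s\int h|E|^2\,dx-s^2\|G_0\|\,\|hE\|^2\ge\frac s2\int h|E|^2\,dx .
\]
Choose first $r$ so that $Cr<c_4/2$, and then $\eta$ sufficiently small. By \eqref{allu}, $\int h|E|^2\,dx\lesssim e^{-c\tau}$. As $H=-i\mu_0^{-1}\curl E$, interior estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cgo}]
In $B(x_0,2\rho)$ the two media agree, so $L_1w_\zeta=0$ there. If $\delta$ is small, \eqref{wbound} allows us to apply Lemma \ref{scatterer} to a multiple of $\hat w=e^{-\zeta^*\cdot x_0}w_\zeta$, with parameter $\zeta^*$. Thus $|\hat w|\lesssim e^{-c\tau}$ in $B(x_0,\eta/2)$ for $\zeta^*\in\tau\Oo'$.

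We first carry this gain to the origin. Write $x=x_0+t\alpha+x_\perp$ with $x_\perp\perp\alpha$, so that the origin has $t=1$ and $x_\perp=0$. Put
\[
g=\exp(-Mt-M^2|x_\perp|^2/4).
\]
Fix $M$ so large that the set $\{t\ge0,\ g\ge e^{-9M/8}\}$ lies in $U\cap\{|x_\perp|<\eta/8\}$. For unit vectors $\xi\perp\alpha$ we have $g''(\alpha,\alpha)+g''(\xi,\xi)\ge M^2g/2$. Hence $\varphi=-t+\varkappa g$ satisfies \eqref{hormander} on this set if $\varkappa>0$ is small. We also take $\varkappa<c/2$.

Apply \eqref{carleman} to $\hat w$ times a cutoff that is supported in this set and equals $1$ where $t\ge\eta/8$ and $g\ge e^{-17M/16}$. The weighted error terms in $t\le\eta/8$ are exponentially small. By \eqref{wbound}, the others are
\[
O\big(\exp(\tau\varkappa e^{-17M/16}+C|\re\zeta^*-\tau\alpha|+C\delta\tau)\big).
\]
At the origin $g=e^{-M}>e^{-17M/16}$. After shrinking $\Oo'$ and taking $\delta$ small, we conclude that
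\[
|w_\zeta(x)|\lesssim e^{-c\tau},\qquad|x|\le c,\quad\zeta^*\in\tau\Oo' .
\]

Next we vary $\zeta$. For $|x|\le r_0$, the bound \eqref{wbound} gives $|w_\zeta(x)|\lesssim e^{C(r_0+\delta)|\zeta|}$ in all of $\Co_-$. The cone
\[
\mathcal K=\{|\theta|=1/8,\ |\arg\lambda|\le\pi/4,\ \cos\arg(\lambda\theta)\le-1/10\}
\]
has a compact base in the connected set $\Co_-$. By the two constants theorem, $|w_\zeta(x)|\lesssim e^{(-c+C(r_0+\delta))|\zeta|}$ on $\mathcal K$. If $r_0$ and $\delta$ are small, this is at most $e^{\re\zeta\cdot x}$. By \eqref{tbound}, the function $f(\zeta)=e^{-\zeta\cdot x}v_\zeta'(x)$ then satisfies
\begin{equation}\label{fbound}
|f(\zeta)|\lesssim e^{C\delta|\zeta|}
\end{equation}
on $\mathcal K$. By \eqref{string}, it satisfies the same bound where $\re\zeta_3\ge0$, and it is of exponential type in $\Co$.

Fix $|\theta|=1/8$. Each of the intervals $\pm[\pi/6,\pi/4]$ contains a value of $\arg\lambda$ with $|\cos\arg(\lambda\theta)|\ge1/10$, and \eqref{fbound} holds on these two rays. The Phragm\'en--Lindel\"of principle extends it to $|\arg\lambda|\le\pi/6$. The maximum principle in $\theta$ then extends it to $\Co_0$.
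\end{proof}

\section{Recovery of coefficients}

\begin{prop}\label{nowall}
Let $R$ be sufficiently large, let $m_0$ be a reference medium, and let $m_1=(\eps_0+sh,\mu_0)$ with $s>0$ small. Then $(m_1,m_2)$ is not an $(R,N)$-wall for any $m_2$ and $N$.
\end{prop}

\begin{proof}
Suppose that it is. We superpose the $v_\zeta$ into beams concentrated on spheres that cut a small cap from $\{x_3\ge0\}$.

Let $a=-e_3$ and $\hat x=(x-a)/|x-a|^2$. Let $e_1',e_2',e_3'$ be an orthonormal frame close to the standard one, let $p$ be close to $1$, and put
\[
\mathbf e=e_1'+ie_2',\qquad z=\mathbf e\cdot\hat x,\qquad y=e_3'\cdot\hat x,\qquad\Phi=z-\frac{(y-p)^2}{1-\bar z}.
\]
With $b=a+\bar{\mathbf e}/2$ and the bilinear square, $(x-b)^2=|x-a|^2(1-\bar z)$ and
\[
\Phi=-p^2+\frac{(\mathbf e+2pe_3'-p^2\bar{\mathbf e})\cdot(x-b)}{(x-b)^2}.
\]
The vector in the numerator is null, so it equals $\zeta(d)$ for some $d\in\C^2$. Consider the quadratic polynomial in $t\in\C^2$
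\[
\Psi(x,t)=\zeta(t)\cdot(x-b)+2(d_2t_1-d_1t_2)-p^2 .
\]
Its Hessian has determinant $-4(x-b)^2$, and its critical value is $\Phi(x)$. The critical point $t(x)$ satisfies $\zeta(t(x))=\nabla\Phi(x)$, which is close to $(1,i,0)\in\Co_0$ for small $x$.

Let $\Sigma$ be a small disc centred at $t(0)$, lying in a real plane on which the Hessian of $\Psi(0,\cdot\,)$ is negative definite. Define
\[
(Z,v')=\tau\int_\Sigma e^{\tau\Psi(0,t)}\big(Z_{\tau\zeta(t)},v'_{\tau\zeta(t)}\big)\,dt_1\,dt_2 .
\]
For $|x|\le r_1$, where $r_1\le r_0$ is an absolute constant, we may translate $\Sigma$ by $t(x)-t(0)$ with an error $O(e^{\tau(\re\Phi-c+C\delta)})$. By \eqref{incident} and Theorem \ref{cgo},
\begin{equation}\label{beam}
Z=e^{\tau\Phi}\Big(\frac{c_0z_0}{|x-a|\sqrt{1-\bar z}}+O(1/\tau)\Big),\qquad|v'|\lesssim e^{\tau(\re\Phi+C\delta)},
\end{equation}
where $c_0\ne0$.

In $B_{r_1}$ we have $m_1=m_0$. The field $\Xi=Y_2[v']-(D-W_2)Z$ vanishes for $x_3<0$, obeys the same bound as $v'$, and satisfies
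\[
(D+W_2)\Xi=-(-\Delta+Q_2)Z=(Q_1-Q_2)Z .
\]
We test this against an ordinary CGO solution. The operator $(D+W_2^t)(D-W_2^t)$ is $-\Delta$ plus a bounded matrix potential. By \cite{SU} and the Kelvin transform, it annihilates a function
\[
Z_2=|x-a|^{-1}e^{-\tau z}(z_2+f_\tau),\qquad\tau\|f_\tau\|+\|\nabla f_\tau\|\lesssim1,
\]
where $z_2=((0,\bar{\mathbf e}),(0,0))$. Then $\tilde Y=\tau^{-1}(D-W_2^t)Z_2$ solves $(D+W_2^t)\tilde Y=0$. Since $\bar{\mathbf e}\cdot\nabla z=2y^2$,
\[
\tilde Y=|x-a|^{-1}e^{-\tau z}\big[((2y^2,\bullet),(0,0))+O_{L^2}(1/\tau)\big].
\]
Let $\chi\in C_c^\infty(B_{r_1})$ equal $1$ in $B_{r_1/2}$. As $D$ is symmetric,
\begin{equation}\label{identity}
\langle\chi(Q_1-Q_2)Z,\tilde Y\rangle=-\langle[D,\chi]\Xi,\tilde Y\rangle .
\end{equation}
On $\supp\nabla\chi\cap\{x_3\ge0\}$ we have $\hat x_3\le1-cr_1^2$. Hence $\re(\Phi-z)\le-cr_1^4$ there, for all $(e_3',p)$ in a fixed neighbourhood of $(e_3,1)$. We now fix $\delta$ so small that the right side of \eqref{identity} decays exponentially.

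Multiply \eqref{identity} by $\sqrt\tau$, use \eqref{q} and \eqref{beam}, and change variables by $dx=|x-a|^6d\hat x$. The Gaussian integral in $y$ cancels the factor $(1-\bar z)^{-1/2}$. Letting $\tau\to\infty$, we get
\[
\int_{e_3'\cdot\hat x=p}\chi\,|x-a|^4(q_1-q_2)\,dS(\hat x)=0 .
\]
The integrand is continuous and supported in $|\hat x|\le1$. Its Radon transform thus vanishes for all $e_3'$ near $e_3$ and all $p>1-c$. By the local support theorem \cite{St}, a compactly supported function with this property vanishes for $\hat x_3>1-c$. So $q_1=q_2$ in a ball $B_{r_2}$ whose radius is an absolute constant.

The symmetry $(E,H,\eps,\mu)\mapsto(H,-E,\mu,\eps)$ produces a second family $v_\zeta$. The proof of Theorem \ref{cgo} uses only holomorphy and the last bound in \eqref{incident}, so it applies to this family with the same $m_1$. It follows that $\Delta\sqrt\mu/\sqrt\mu-\eps\mu$ is also the same for the two media in $B_{r_2}$.

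Therefore $g=(\sqrt{\eps_1}-\sqrt{\eps_2},\sqrt{\mu_1}-\sqrt{\mu_2})$ satisfies $|\Delta g|\lesssim|g|$ in $B_{r_2}$. It vanishes for $x_3<0$, and hence in all of $B_{r_2}$. If $R\ge R(\delta)$ and $1/R<r_2$, this contradicts Definition \ref{wall}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $R$ as in Proposition \ref{nowall}, and fix a countable dense set of orientation preserving similarities $S$ with $S(\overline B_R)\subset\Omega$. For each such $S$ and each integer $N$, let $\mathcal E(S,N)$ be the set of $m_1\in\mathcal M$ such that $(m_1^S,m_2)$ is an $(R,N)$-wall for some $m_2$ with
\[
\|m_2\|_{W^{4,\infty}(B_R)}\le N,\qquad\re\eps_2,\ \re\mu_2\ge1/N .
\]

We claim that $\mathcal E(S,N)$ is closed. Given a convergent sequence in this set, pass to a subsequence for which the second media converge in $C^3$. Conditions (i) and (ii) pass to the limit. For (iii), let $L^{(k)}\to L$ be the operators of either sequence of media. Their inverses $G^{(k)}$ in $B_R$ are uniformly bounded. If $Lv=0$ in a ball $B$, then $v-G^{(k)}(1_B(L^{(k)}-L)v)$ solves $L^{(k)}u=0$ in $B$ and converges to $v$. A weak limit of the continuations of these solutions is a continuation of $v$ with the required bound.

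Suppose that $\mathcal E(S,N)$ contains a nonempty open set. Since polynomials are dense in $C^\infty(\overline\Omega)$, this open set contains some $m$ such that $m_0=m^S$ is a reference medium. For small $s$ it also contains a medium whose pullback is $(\eps_0+sh,\mu_0)$. This contradicts Proposition \ref{nowall}.

Let $\mathcal G$ be the complement of the union of the sets $\mathcal E(S,N)$. By Baire's theorem it is a dense $G_\delta$ set. If $m_1\not\equiv m_2$ have the same restrictions to $V$, Proposition \ref{reduction} shows that $m_1\notin\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose $\Gamma$ with $\overline\Gamma\subset\Gamma_1$. Let $V$ be the connected interior of a small neighbourhood in $\overline\Omega$ of the given point of $\Gamma_2$, so that $m_1=m_2$ in $V$. Elements of $\Sp_1(\Gamma)$ and $\Sp_2(\Gamma)$ with the same trace $\nu\times E$ have the same Cauchy data on $\Gamma_2$. They agree in $V$ by unique continuation, and Theorem \ref{main2} applies.
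\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We repeat the argument with $L=-\Delta+q$ and its Dirichlet inverse $G$. Here $q^S=\ell^2q\circ S$, the spaces $\Sp_j(\Gamma)$ consist of $H^1$ solutions, Definition \ref{wall}(i) becomes $|q_j|\le R^{-3}$, and reference potentials are real polynomials. Commutators with cutoffs are now of first order, and interior estimates control them. With these changes Section 2 applies as it stands.

In Section 3 the Dirac reduction is not needed. We take $v_\zeta=Z_\zeta$ with the Cauchy data of $e^{\zeta\cdot x}$ on $x_1=-5$, and $q_1=q_0+sh$. In Lemma \ref{scatterer}, $u_\xi$ has Cauchy data $(e^{\xi\cdot x},0)$ or $(0,e^{\xi\cdot x})$, and the last test solution is the complex conjugate of $w+G_0(shw)$. In Proposition \ref{nowall} we take $\Xi=v'-Z$, which satisfies $L_2\Xi=(q_1-q_2)Z$, and $\tilde Y=Z_2$ with $L_2Z_2=0$ and $z_2=1$. This gives $q_1=q_2$ in $B_{r_2}$. The remaining steps are unchanged.

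For conductivities put $q=\Delta\sqrt\gamma/\sqrt\gamma$. The map $\gamma\mapsto q$ is continuous. It is also open, as one sees by solving $(-\Delta+q')w=0$ with $w=\sqrt\gamma$ on $\partial\Omega$, for $q'$ near $q$. So the inverse image of a dense $G_\delta$ set is a dense $G_\delta$ set. Under the hypotheses of Theorem \ref{main1}, the solutions $\sqrt{\gamma_j}\,u_j$ of the two Schr\"odinger equations have the same restrictions to $V$. Hence $q_1=q_2$, and $\sqrt{\gamma_1}=\sqrt{\gamma_2}$ by unique continuation from $V$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{cauchy}]
The function $g=e^{-\xi\cdot y}Z$ must solve $\partial_t^2g-\sigma^2g=Pg$, where $P=-2\xi\cdot\nabla_y-\Delta_y+Q$. We take $g=\sum_jg_j$, where
\[
g_0=\cosh(\sigma t)f_0+\frac{\sinh\sigma t}{\sigma}f_1,\qquad g_{j+1}=\int_0^t\frac{\sinh\sigma(t-t')}{\sigma}Pg_j(t')\,dt' .
\]
These functions are entire in $\xi$. By symmetry we may assume $0\le t\le T$. The kernel is bounded by $e^{(t-t')\re\sigma}\min(t-t',1/|\sigma|)$.

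Let $\|\cdot\|_r$ be the supremum over the polydisc of radius $r$ in $y$, where $r$ is large. Shrink the radius from $2r$ to $r$ in $j$ equal steps. In each step $P$ has norm at most
\[
b_j=C(|\xi|j/r+j^2/r^2)+M,
\]
where $M$ depends on $Q$, $r$ and $T$. Hence
\begin{equation}\label{picard}
e^{-t\re\sigma}\|g_j\|_r\lesssim\frac{b_j^jT^{2j}}{(2j)!}\le\Big(\frac{CT^2|\xi|}{rj}\Big)^j+\Big(\frac{CT^2}{r^2}\Big)^j+\Big(\frac{CT^2M}{j^2}\Big)^j .
\end{equation}
The sum over $j$ is $O(e^{CT^2|\xi|/r})$. Since $r$ is arbitrary, the first assertion follows.

For the second we may assume $|\sigma|\ge Mr$. Now $g_0=e^{\sigma t}z_0+O(e^{t\re\sigma}/|\sigma|)$, so $\|Pg_0\|_{2r}\lesssim e^{t\re\sigma}$. If $1\le j\le|\sigma|$, then $b_j\le C|\sigma|j/r$, and
\[
e^{-t\re\sigma}\|g_j\|_r\lesssim\frac{b_j^{j-1}T^j}{|\sigma|^jj!}\lesssim\frac1{|\sigma|}\Big(\frac{CT}{r}\Big)^{j-1}.
\]
If $j>|\sigma|$, the right side of \eqref{picard} is at most $2^{-j}$ for large $r$. Summing over $j$ proves the claim.
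\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Let $t=\log(|x+e_3|/|x-e_3|)$, and choose $t_0>0$ with $\overline\Gamma_1\subset\{t>2t_0\}$ and $\overline\Gamma_2\subset\{t<-2t_0\}$. Let $b\in C_c^\infty((-t_0,t_0))$ be nonnegative and not even, and put
\[
\mu_1=\mu_2=\frac2{1+|x|^2},\qquad\eps_1=(1+b(t))\mu_1,\qquad\eps_2=(1+b(-t))\mu_1 .
\]
With the metric $|\nabla t|^2dx^2$, the ball is the product of the $t$-axis and a hemisphere. Regard $E$ and $H$ as $1$-forms. The conformal change divides $\eps$ and $\mu$ by $|\nabla t|$, so the media become $(1+b(\pm t),1)/\cosh t$.

Let $(E_j,H_j)$ be a smooth solution for $m_j$ with $\supp(\nu\times E_j)\subset\Gamma_j$. By reflection in the equator, the first solution extends to $\{t<2t_0\}\times S^2$ and the second to $\{t>-2t_0\}\times S^2$. By \eqref{green}, applied in $|t|>t_0$, and by the symmetry of the admittance maps, it suffices to show that
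\[
F(t)=\int_{\{t\}\times S^2}\partial_t\cdot(E_1\times H_2-E_2\times H_1)\,dS
\]
satisfies $F(t_0)=F(-t_0)$.

Expand the parts of $E_j$ and $H_j$ tangent to $S^2$ as $\sum y_j(t)X$ and $\sum z_j(t)\,\partial_t\times X$. Here $X$ runs over a real orthonormal basis of gradients and rotated gradients of spherical harmonics. Then $F=\sum(y_1z_2-y_2z_1)$. The modes decouple, and each satisfies a system $y'=pz$, $z'=qy$ whose coefficients depend on $t$ only through the values of the medium.

The pairs $(y_2(t),z_2(t))$ and $(y_1(-t),-z_1(-t))$ therefore solve the same system for $t>-2t_0$. Both tend to zero as $t\to\infty$, so their constant Wronskian vanishes and they are linearly dependent. Each term of $F$ is thus a multiple of $y_1(t)z_1(-t)+y_1(-t)z_1(t)$, which is even in $t$.
\end{proof}

\end{document}
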